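\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\stirling}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Cut hyperplanes of random walks]{Cut hyperplanes of random walks, absorption probabilities, and capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
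A hyperplane cuts a path in $\R^d$ if the path runs on one side of it up to some time and on the other side afterwards. We find, up to constant factors, the probability that an $n$-step random walk is cut by a hyperplane whose normal lies in an arbitrary compact set $\Theta$ of directions. If the increments are centered and non-degenerate and have $2+\eta$ moments, this probability is comparable to the capacity of $\Theta$ for the kernel $\min\{|u-v|^{-1},\log n\}$. In particular, a planar walk has a cut line with probability of order $1/\log\log n$. This is the two-dimensional counterpart of the rate $1/\log n$ found by Peres (1996) for points of increase.

For Brownian motion, the corresponding probability is comparable to the Riesz $1$-capacity of $\Theta$. This criterion contains the non-increase theorem of Dvoretzky, Erd\H os and Kakutani (1961), the theorem of Bass and Burdzy (1999) that planar Brownian motion has no cut lines, and Pemantle's result that cut planes exist in space. It also shows that the directions of increase form a set of Hausdorff dimension $d-2$ when $d\ge3$.
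\end{abstract}

\maketitle

\section{Introduction}

\subsection{The cutting problem for random walks}
Let $S_0=0$ and $S_k=\xi_1+\dots+\xi_k$ be a random walk in $\R^d$ with i.i.d.\ increments. We call $k\in\{0,\dots,n\}$ a \emph{cut time in direction} $u\in\Sp$ if
\begin{equation}\label{eq:cut}
\max_{0\le i\le k}\ip{u}{S_i}\le\min_{k\le j\le n}\ip{u}{S_j}.
\end{equation}
The hyperplane through $S_k$ with normal $u$ then separates the past of the walk from its future. The cut is \emph{strict} if no other $S_i$ lies on this hyperplane. For $d=1$ and $u=1$, cut times are known as points of increase.

For a prescribed $k$ this is an absorption problem. Indeed, $k$ is a strict cut time in some direction if and only if the origin lies outside the joint convex hull of the two independent walks $(S_k-S_{k-i})_{1\le i\le k}$ and $(S_{k+j}-S_k)_{1\le j\le n-k}$. Suppose that the increments are symmetric and charge no affine hyperplane. Kabluchko, Vysotsky and Zaporozhets \cite[Section~2.4]{KVZ}, \cite{KVZ2} computed the probability of this event by counting Weyl chambers of type $B_k\times B_{n-k}$. Summing their formula over $k$, one finds that the mean number of cut times is
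\begin{equation}\label{eq:mean}
\frac2{n!}\left(\stirling{n+1}{d}+\stirling{n+1}{d-2}+\dots\right)\sim\frac{2(\log n)^{d-1}}{(d-1)!},
\end{equation}
where the brackets are Stirling numbers of the first kind. Exact absorption probabilities are now also available for walks without symmetry \cite{BZ} and for Brownian motion \cite{Kab}.

These formulas do not tell whether a cut time \emph{exists}, because cut times come in large clusters. On the line, Dvoretzky, Erd\H os and Kakutani \cite{DEK} proved that Brownian motion has no points of increase. Peres \cite{Peres} showed that a simple walk, or a walk with symmetric continuous increments, has one with probability of order $1/\log n$. Whether planar Brownian motion increases in some exceptional direction remained open for a long time. Bass and Burdzy \cite{BB} devoted a memoir to proving that it does not. They also report Pemantle's result that exceptional directions exist in dimension three. We know of no earlier rate for random walks in the plane.

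We say that the walk is \emph{admissible} if $\xi_1$ has zero mean, a non-degenerate covariance matrix, and $\E|\xi_1|^{2+\eta}<\infty$ for some $\eta>0$. Neither symmetry nor general position is required, so the simple random walk on $\Z^d$ is admissible. We write $x\asymp y$ if $x/y$ stays between two positive constants.

\begin{theorem}\label{th:intro}
For every admissible walk in $\R^d$ and all $n\ge3$,
\[
\P[S_0,\dots,S_n\text{ has a cut time in some direction}]\asymp
\begin{cases}
1/\log n,& d=1,\\
1/\log\log n,& d=2,\\
1,& d\ge3.
\end{cases}
\]
\end{theorem}

Thus the plane is critical. The mean in \eqref{eq:mean} tends to infinity there, and yet the probability of a cut tends to zero, at a doubly logarithmic rate.

\subsection{The equivalent problem in potential theory}
The three cases of Theorem~\ref{th:intro} are instances of one statement. We restrict the direction $u$ to an arbitrary compact set $\Theta\subset\Sp$, and show that the probability of a cut is comparable to a capacity of $\Theta$; see Theorems~\ref{th:walk} and~\ref{th:BM}. For Brownian motion this is the Riesz capacity with kernel $|u-v|^{-1}$. A point and a circle have zero capacity, while a two-dimensional sphere has positive capacity. This accounts for the three results on Brownian motion quoted above, and our proof uses none of them.

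The lower bounds follow from the second moment method. The difficulty lies in the upper bounds. The usual way to bound a hitting probability by a capacity is to condition on the first hit. Here the first cut time depends on the whole future of the path, and the monotonicity exploited in \cite{Peres} is lost once the direction may vary.

We argue by induction over angular scales instead. The main step, Proposition~\ref{prop:key}, is a correlation inequality. If two sets of directions lie in a common cap of radius $\delta$, then
\[
\P[\text{both contain a cut direction}]\ \ge\ \frac c\delta\,p_1p_2,
\]
where $p_1$ and $p_2$ are the two individual probabilities. It is proved by inserting two short paths, each with its own cut, into one long path. Inclusion--exclusion along the dyadic tree of directions then produces a measure of small energy. This last step is modeled on Lyons' theorem on percolation on trees \cite{Lyons}, with the passage from trees to Euclidean space as in \cite{PP}. Our Lemma~\ref{lem:good} plays the role of Lawler's separation lemma \cite{Lawler}.

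\medskip
The paper is organized as follows. The capacity estimates are stated in Section~\ref{sec:main}. Section~\ref{sec:half} collects bounds for Brownian motion in half-spaces, and Section~\ref{sec:approx} establishes the correlation inequality. The main results are proved in Section~\ref{sec:proofs}. Some open questions are listed at the end.

\section{Main results: random walks and Brownian motion}\label{sec:main}

For $L\in[1,\infty]$ and a non-empty compact set $\Theta\subset\Sp$, put
\[
I_L(\mu)=\iint\min\{|u-v|^{-1},L\}\,\mu(du)\,\mu(dv),\qquad
\Cp_L(\Theta)=\frac1{\inf_\mu I_L(\mu)},
\]
where $\mu$ runs over the probability measures on $\Theta$. Thus $\Cp_\infty$ is the Riesz $1$-capacity. Comparing the kernels gives
\begin{equation}\label{eq:capfacts}
\frac1L\le\Cp_L(\Theta)\le\Cp_{L'}(\Theta)\le\frac L{L'}\Cp_L(\Theta),\qquad 1\le L'\le L<\infty.
\end{equation}
By weak compactness and monotone convergence, $\Cp_L(\Theta)$ decreases to $\Cp_\infty(\Theta)$ as $L\to\infty$.

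\subsection{Random walks}
Let $\pi_n(\Theta)$ be the probability that $S_0,\dots,S_n$ has a cut time in some direction $u\in\Theta$.

\begin{theorem}\label{th:walk}
For every admissible walk there are $c,C>0$ such that, for all $n\ge3$ and all non-empty compact $\Theta\subset\Sp$,
\[
c\,\Cp_{\log n}(\Theta)\le\pi_n(\Theta)\le C\,\Cp_{\log n}(\Theta).
\]
The lower bound remains true if only strict cut times in $[n/3,2n/3]$ are counted.
\end{theorem}

\subsection{Brownian motion}
Let $W$ be a standard Brownian motion in $\R^d$. Cut times of $W$ on a time interval are defined as in \eqref{eq:cut}. Let $\pi(\Theta)$ be the probability that $W$ has a cut time on $[0,1]$ in some direction $u\in\Theta$.

\begin{theorem}\label{th:BM}
There are $c,C>0$, depending only on $d$, such that for all non-empty compact $\Theta\subset\Sp$,
\[
c\,\Cp_\infty(\Theta)\le\pi(\Theta)\le C\,\Cp_\infty(\Theta).
\]
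The lower bound remains true if only cut times in $[1/3,2/3]$ are counted.
\end{theorem}

Call $u$ a \emph{direction of increase} if some $t>0$ is a cut time in direction $u$ on some interval containing $t$ in its interior. Denote the random set of these directions by $U$, and Hausdorff dimension by $\dim$.

\begin{corollary}\label{cor:dim}
If $\Cp_\infty(\Theta)=0$, then $U\cap\Theta=\varnothing$ a.s. If $\Cp_\infty(\Theta)>0$, then a.s.\ $U\cap\Theta\ne\varnothing$ and $\dim(U\cap\Theta)=\dim\Theta-1$. In particular, a.s.\ $U$ is empty for $d\le2$, and $\dim U=d-2$ for $d\ge3$.
\end{corollary}

Sets of finite length have zero $1$-capacity. Hence, in any dimension, a given rectifiable curve of directions a.s.\ contains no direction of increase.

\section{Brownian motion in half-spaces}\label{sec:half}

From now on $d\ge2$. The case $d=1$ follows by adding an independent Gaussian coordinate. The letters $c,C$ denote positive constants that may change from line to line. In Sections~\ref{sec:half} and~\ref{sec:approx} they depend only on $d$.

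For $e\in\Sp$ let $\Gamma(e,\delta)=\{u\in\Sp:|u-e|\le\delta\}$. For $a,t>0$ put
\[
H_u(a,t)=\{\ip u{W_r}\ge-a\text{ for all }r\le t\},\qquad H_\Gamma(a,t)=\bigcup_{u\in\Gamma}H_u(a,t).
\]
The reflection principle gives $\P[H_u(a,t)]\le a/\sqrt t$.

\subsection{Nearly parallel half-spaces}
Over a range of about $1/\delta$ dyadic time scales, all directions of a cap of radius $\delta$ behave alike. The first two lemmas make this precise.

\begin{lemma}\label{lem:cap}
There is $C_0\ge5$ such that, for $\Gamma=\Gamma(e,\delta)$, $C_0\delta\le\gamma\le1/2$ and all $a,t>0$,
\begin{align}
\P[H_\Gamma(a,t)]&\le4\,(a/\sqrt t)^{1-\gamma},\label{eq:cap1}\\
\P[H_\Gamma(a,t)\setminus H_e(a,t)]&\le C(\delta/\gamma)^{1/2}(a/\sqrt t)^{1-\gamma}.\label{eq:cap2}
\end{align}
\end{lemma}

\begin{proof}
By scaling, $\P[H_\Gamma(a,t)]=\phi(a/\sqrt t)$ for a non-decreasing function $\phi$. We have $\phi(0+)=0$, because $\Gamma$ is compact and $W$ immediately enters the open cone $\{x:\ip ex<-\delta|x|\}$.

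Let $\sigma$ be the first time at which $\ip eW=-a$. For $u\in\Gamma$ we have $\ip u{W_\sigma}\le-a+\delta|W_\sigma|$. Hence, on $H_\Gamma(a,t)\cap\{\sigma\le t\}$, the path $W_{\sigma+\cdot}-W_\sigma$ satisfies $H_\Gamma(\delta|W_\sigma|,t-\sigma)$. The law of $V=\delta|W_\sigma|/a$ does not depend on $a$. The Cauchy tail bound $\P[|W_\sigma|>ax]\le C/x$ gives
\begin{equation}\label{eq:V}
\E V^{1-\gamma}\le C\delta^{1-\gamma}/\gamma=C(\delta/\gamma)^{1-\gamma}\gamma^{-\gamma}\le C(\delta/\gamma)^{1/2}.
\end{equation}
Choose $C_0$ so large that $\E(\sqrt2V)^{1-\gamma}\le1/2$. Splitting according to whether $\sigma>t/2$, we get
\[
\phi(x)\le2x^{1-\gamma}+\E\,\phi(\sqrt2Vx).
\]
Iterate this with independent copies $V_i$ of $V$. The product of the factors $\sqrt2V_i$ tends to zero in probability, so the remainder vanishes and \eqref{eq:cap1} follows.

By \eqref{eq:cap1}, the left-hand side of \eqref{eq:cap2} is at most
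\[
4\,\E\bigl[(aV/\sqrt{t-\sigma})^{1-\gamma};\ \sigma\le t\bigr].
\]
The contribution of $\{\sigma\le t/2\}$ is bounded using \eqref{eq:V}. On $[t/2,t]$ the density of $\sigma$ is at most $Ct^{-1}\min\{1,a/\sqrt t\}$, and $\E[(aV)^{1-\gamma}\mid\sigma]\le C(\delta\max\{a,\sqrt t\})^{1-\gamma}$. So this range contributes at most $C\delta^{1-\gamma}(a/\sqrt t)^{1-\gamma}$.
\end{proof}

For a given cap $\Gamma(e,\delta)$, define
\[
R(a,t)=\bigcap_{u\in\Gamma(e,\delta)}H_u(a,t)\ \cap\ \Bigl\{\max_{r\le t}|W_r|\le3\sqrt t,\ \ip e{W_t}\ge2\sqrt t\Bigr\}.
\]

\begin{lemma}\label{lem:R}
There is $\eps_0>0$ such that $\P[R(a,t)]\ge ca/\sqrt t$ whenever $m\ge2$, $\delta m\le\eps_0$ and $a^2\le t\le3\cdot2^ma^2$.
\end{lemma}

\begin{proof}
With probability at least $ca/\sqrt t$, the coordinate $\ip eW$ stays in $[-a/2,\frac52\sqrt t]$ until time $t$ and ends above $2\sqrt t$, while the component of $W$ in $e^\perp$ has norm at most $\sqrt t$ throughout. This is the usual boundary estimate for the heat kernel of an interval, combined with independence.

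Normalize the vectors $e\pm2\sqrt d\,\delta f$, where $f$ runs over an orthonormal basis of $e^\perp$, and call the results $u_1,\dots,u_{2d-2}$. For small $\eps_0$, each $u\in\Gamma(e,\delta)$ is a non-negative combination of the $u_i$ with coefficients summing to at most $2$. So the events $H_{u_i}(a/2,t)$ together imply $H_u(a,t)$. Apply \eqref{eq:cap2} with $\gamma=1/m$ to the cap $\Gamma(u_i,2\sqrt d\,\delta)$, which contains $e$. Since $(t/a^2)^{1/(2m)}\le2$, we obtain
\[
\P[H_e(a/2,t)\setminus H_{u_i}(a/2,t)]\le C\eps_0^{1/2}a/\sqrt t.
\]
Subtracting these terms proves the claim if $\eps_0$ is small.
\end{proof}

\subsection{Two classical estimates}
The next bound goes back to Spitzer \cite{Spitzer}. We need it uniformly in the angle.

\begin{lemma}\label{lem:wedge}
If $u$ and $v$ make an angle $\vartheta\le\pi/2$ and $\alpha=\pi/(\pi-\vartheta)$, then $\P[H_u(a,t)\cap H_v(a,t)]\le C(a/\sqrt t)^\alpha$.
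\end{lemma}

\begin{proof}
We may assume that $\vartheta>0$. The event says that a planar Brownian motion stays in a wedge of opening $\pi-\vartheta$, starting within $\sqrt2a$ of the apex. The map $z\mapsto z^\alpha$ shows that it reaches distance $\rho$ from the apex inside the wedge with probability at most $C(a/\rho)^\alpha$.

Let $\sigma_i$ be the first time at which this distance is at least $2^{-i}\sqrt t$. If $\sigma_0>t$, take the largest $i$ with $\sigma_i-\sigma_{i+1}>2^{-i-1}t$; then $\sigma_{i+1}\le t$. Given the path up to $\sigma_{i+1}$, such a delay has probability at most $C\exp(-c2^i)$. Hence the probability in question is at most $C(a/\sqrt t)^\alpha\bigl(1+\sum_{i\ge0}2^{2i}\exp(-c2^i)\bigr)$.
\end{proof}

The following is a version of Peres' bound \cite{Peres}. We include a short renewal proof.

\begin{lemma}\label{lem:1d}
Let $Y$ be a linear Brownian motion and $\eps\le1/2$. The probability that some $t\in[0,1]$ satisfies $\max_{[0,t]}Y\le\min_{[t,1]}Y+\eps$ is at most $C/\log(1/\eps)$.
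\end{lemma}

\begin{proof}
For $s\in[1/2,1]$, the event for $[0,1]$ implies the same event for $[0,s]$ or for $[1-s,1]$. We may therefore replace $[0,1]$ by $[0,\zeta]$, where $\zeta$ is an independent exponential time of mean $2$. Let $\tau_j$ be the hitting time of $j\eps$, and for $j\ge0$ put
\[
A_j=\{\tau_j<\zeta,\ Y>(j-3)\eps\text{ on }[\tau_j,\zeta]\}.
\]
Given a time $t$ as in the statement, let $j\eps$ be the first multiple of $\eps$ exceeding $\max_{[0,t]}Y$. If $\tau_j<\zeta$, then $A_j$ holds. Otherwise $\max_{[0,\zeta]}Y-Y_\zeta\le2\eps$, which has probability at most $2\eps$.

Let $A_j^*=A_j\setminus\bigcup_{i<j}A_i$. On $A_j$, the occurrence of $A_i$ for $i<j$ is decided by the path up to $\tau_j$. The strong Markov property gives, for $k\ge0$,
\[
\P[A_j^*\cap A_{j+k}]=b_k\,\P[A_j^*],\qquad b_k=\P[\tau_k<\tau_{-3}\wedge\zeta]=\frac{\sinh3\eps}{\sinh(k+3)\eps}.
\]
Summing over $j$ and $k$,
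\[
\P\Bigl[\bigcup_jA_j\Bigr]\sum_kb_k=\sum_j\P[A_j]=\sum_je^{-j\eps}(1-e^{-3\eps})\le3.
\]
It remains to note that $\sum_kb_k\ge c\log(1/\eps)$.
\end{proof}

\section{Approximate cuts and a correlation inequality}\label{sec:approx}

An \emph{approximate cut} of $W$ on a compact interval $J$ is a triple $(t,u,y)\in J\times\Sp\times\R$ such that, for $r\in J$,
\[
\ip u{W_r}\le y+1\ \text{ if }r\le t,\qquad\ip u{W_r}\ge y\ \text{ if }r\ge t.
\]
A \emph{scale} is a number $2^i$ with $i\in\Z$. A \emph{window of scale} $w$ is an interval $J=[s,s+3w]$, and its \emph{core} is $[s+w,s+2w]$. We write $D(J)$ for the diameter of $W(J)$.

For a non-empty compact $\Theta\subset\Sp$, let $E_\Theta(J)$ be the event that $W$ has an approximate cut on $J$ with $t$ in the core and $u\in\Theta$. This is a closed set of paths, and it depends only on the increments inside $J$. Put
\[
F_\Theta(w)=\P[E_\Theta([0,3w])]>0.
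\]
We omit the index $\Theta$ when it is fixed. All constants below are independent of $\Theta$.

\subsection{Good windows}
Given $M$, a window $J=[s,s+3w]$ is called \emph{$\Theta$-good} if $D(J)\le M\sqrt w$ and $E_\Theta(J)$ is realized by a triple with the margins
\[
\ip u{W_s}\le y+1-\sqrt w,\qquad\ip u{W_{s+3w}}\ge y+\sqrt w.
\]

\begin{lemma}\label{lem:good}
The constant $M=M(d)$ can be chosen so that, for $\Theta\subset\Gamma(e,1/10)$ and every window $J$ of scale $w$,
\[
\P[J\text{ is $\Theta$-good}]\ge cF(w),\qquad\E[D(J)^2;\,E(J)]\le CwF(w).
\]
\end{lemma}

\begin{proof}
Let $g(w)$ be the probability that a window of scale $w$ is good.

\emph{Step 1: extension.} Prolong a good window $[s,s+3w]$ by $3w/2$ on each side. Suppose that both $W_{s+3w+r}-W_{s+3w}$ and $W_s-W_{s-r}$ stay within $\sqrt w/4$ of $re/\sqrt w$ for $r\le3w/2$. Then the cut survives, the margins exceed $\sqrt{2w}$, and the diameter grows by at most $4\sqrt w$. If $M\ge10$, the new window is good. Hence
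\[
g(2w)\ge2^{-\kappa}g(w)
\]
for some $\kappa>0$ that depends on $d$ but not on $M$. Put $G(w)=\max_{v\le w}(v/w)^\kappa F(v)$, the maximum being over scales. It is attained because $0<F\le1$.

\emph{Step 2: the diameter.} We claim that
\begin{equation}\label{eq:tail}
\P[E(J),\ D(J)>x\sqrt w]\le Ce^{-cx^2}G(w),\qquad x\ge0.
\end{equation}
It suffices to consider $x\ge1$. Let $t$ be the time of a cut realizing $E(J)$. Bisect the core repeatedly, always keeping a half that contains $t$. This gives windows $J=J_0\supset J_1\supset\cdots$ of scales $2^{-i}w$, and all the events $E(J_i)$ occur. Let $\Delta_i$ be the sum of the diameters of $W$ over the two intervals forming $J_{i-1}\setminus J_i$. Then $D(J)\le\sum_{i\ge1}\Delta_i$. So $D(J)>x\sqrt w$ forces $\Delta_i>cx2^{-i/4}\sqrt w$ for some $i$.

There are $2^i$ possible positions of $J_i$, and for each of them $\Delta_i$ is independent of $E(J_i)$. The left-hand side of \eqref{eq:tail} is thus at most
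\[
\sum_{i\ge1}2^iF(2^{-i}w)\,C\exp(-cx^22^{i/2})\le CG(w)\sum_{i\ge1}2^{(1+\kappa)i}\exp(-cx^22^{i/2}),
\]
which proves the claim.

\emph{Step 3: the margins.} Let $v$ attain the maximum in $G(w)$. Then $G(v)=F(v)$. By \eqref{eq:tail} there is $x_0=x_0(d)$ such that the event $A=E([0,3v])\cap\{D([0,3v])\le x_0\sqrt v\}$ has probability at least $F(v)/2$.

Add the function $h(r)=2re/\sqrt v$ to a path in $A$, and replace $y$ by $y+\ip u{h(t)}$. Since $\ip ue\ge1/2$, the inequality required at time $r$ improves by at least $|r-t|/\sqrt v$. As $t$ lies in the core, the new path is good with $M=\max\{10,x_0+6\}$. By the Cameron--Martin formula,
\[
g(v)\ge\E\bigl[\exp(-2\ip e{W_{3v}}/\sqrt v-6);\,A\bigr]\ge cF(v).
\]
Step~1 now gives $g(w)\ge(v/w)^\kappa g(v)\ge cG(w)$. Since $g\le F\le G$, these three functions are comparable. Both assertions follow, the second one by integrating \eqref{eq:tail}.
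\end{proof}

\subsection{Cuts with direction in a small cap}
Suppose that $(t,u,y)$ is an approximate cut on some interval, and that $t$ belongs to a subinterval $J=[s,s']$. Then
\begin{equation}\label{eq:outer}
\ip u{W_{s'+r}-W_{s'}}\ge-1-D(J),\qquad\ip u{W_s-W_{s-r}}\ge-1-D(J)
\end{equation}
for $r\ge0$, as long as $s'+r$ and $s-r$ remain in the larger interval. The two \emph{outer paths} $W_{s'+\cdot}-W_{s'}$ and $W_s-W_{s-\cdot}$ are Brownian motions, independent of each other and of the increments in $J$.

\begin{lemma}\label{lem:scales}
Let $\Theta\subset\Gamma(e,\delta)$. Let $m\ge2$ be an integer with $C_0\delta m\le1$, let $w\ge1$ be a scale, and put $T=2^mw$. Then
\begin{equation}\label{eq:scales}
F(T)\le CF(w)\qquad\text{and}\qquad F(T)\le\frac{C_1}m+C_1(\delta m)^{1/2}F(w),
\end{equation}
where $C_1\ge1$ depends only on $d$.
\end{lemma}

\begin{proof}
Put $N=2^m$, $\gamma=1/m$ and $\Gamma=\Gamma(e,\delta)$, so that $N^\gamma=2$. Divide $[T,2T]$ into $N$ equal parts and view them as cores of windows $J$ of scale $w$. The outer paths of these windows within $[0,3T]$ have duration at least $T/2$.

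On $E([0,3T])$ there is a window $J$ such that $E(J)$ occurs and both outer paths satisfy $H_\Gamma$ with $a=1+D(J)$. By \eqref{eq:cap1} and Lemma~\ref{lem:good}, for each $J$ this has probability at most
\[
C\,\E\Bigl[\Bigl(\frac{1+D(J)}{\sqrt T}\Bigr)^{2-2\gamma};\,E(J)\Bigr]\le CN^{\gamma-1}F(w).
\]
Summing over $J$ gives the first inequality.

If, in addition, one of the outer paths violates $H_e$, then \eqref{eq:cap2} yields an extra factor $C(\delta m)^{1/2}$. This accounts for the last term in \eqref{eq:scales}. The probability that some window has $D(J)>N^{1/4}\sqrt w$ is at most $CN\exp(-c\sqrt N)\le C/m$. In the remaining case, both outer paths of some window $J$ with left endpoint $s$ satisfy $H_e$, and $Y=\ip eW$ obeys
\[
\max_{[0,s]}Y-\min_{[s,3T]}Y\le3(1+D(J))\le6N^{-1/4}\sqrt T.
\]
By scaling and Lemma~\ref{lem:1d}, this has probability at most $C/m$.
\end{proof}

\begin{lemma}\label{lem:apriori}
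If $\Theta\subset\Gamma(e,\delta)$ and $L\ge1$ is an integer, then $F_\Theta(2^L)\le C(\delta+1/L)$.
\end{lemma}

\begin{proof}
Fix $\eps\le1/C_0$ with $C_1\eps^{1/2}\le1/4$, and put $K=4C_1/\eps$. We prove the bound with the constant $K$ by induction on $L$. Let $\lambda=\min\{\eps/\delta,L/2\}$, so that $1/\lambda\le(\delta+1/L)/\eps$. If $\lambda<2$, then $F\le1\le2/\lambda$ and we are done. Otherwise apply \eqref{eq:scales} with $m=\lfloor\lambda\rfloor\ge\lambda/2$. Since $L-m\ge L/2$,
\[
F(2^L)\le\frac{2C_1}\lambda+\frac K4\Bigl(\delta+\frac2L\Bigr)\le K\Bigl(\delta+\frac1L\Bigr).\qedhere
\]
\end{proof}

\subsection{The correlation inequality}

\begin{proposition}\label{prop:key}
There is $\delta_0=\delta_0(d)>0$ with the following property. Let $T=2^L$ be a scale with $L\ge1$, let $1/L\le\delta\le\delta_0$, and let $\Theta_1,\Theta_2\subset\Gamma(e,\delta)$ be non-empty and compact. Then
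\[
\P\bigl[E_{\Theta_1}([0,3T])\cap E_{\Theta_2}([0,3T])\bigr]\ge\frac c\delta\,F_{\Theta_1}(T)\,F_{\Theta_2}(T).
\]
\end{proposition}

\begin{proof}
Put $p_i=F_{\Theta_i}(T)$, $\eps=\min\{\eps_0,1/C_0\}$, $m=\lfloor\eps/\delta\rfloor$, $N=2^m$ and $w=T/N$. Then $w\ge1$, and $m$ is as large as we wish if $\delta_0$ is small. Divide $[0,3T]$ into consecutive windows $J_1,\dots,J_N$ of scale $w$. Those contained in $[T,2T]$ are called \emph{central}; there are at least $N/4$ of them.

By Lemmas~\ref{lem:good} and~\ref{lem:scales}, a window is $\Theta_i$-good with probability at least $c_1p_i$, where $c_1=c_1(d)>0$. Let $0<\rho\le c_1/2$, to be fixed later. Using independent extra randomness in each window, we give it type~$1$, type~$2$ or no type, in such a way that type $i$ has probability exactly $a_i=\rho p_i$ and is given only to $\Theta_i$-good windows. For example, choose $i$ by a fair coin and then discard good windows with a suitable probability. Lemma~\ref{lem:apriori} gives $p_i\le C\delta$, whence
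\begin{equation}\label{eq:thin}
(a_1+a_2)m\le C\rho.
\end{equation}

Call a central window \emph{active} if it has a type and both of its outer paths within $[0,3T]$ satisfy $H_u$ with $a=\sqrt w$ for \emph{all} $u\in\Gamma(e,\delta)$. Because of the margins, an active window of type $i$ realizes $E_{\Theta_i}([0,3T])$. Let $Z$ be the number of pairs $j<k$ such that $J_j$ is active of type~$1$ and $J_k$ is active of type~$2$. It suffices to bound $\P[Z\ge1]$ from below.

\emph{Pairs.} Take central windows $J_j,J_k$ with $k-j\ge M^2+1$. Let $2t=3(k-j-1)w$ be the length of the gap between them, so that $t\ge M^2w$. Require that $J_j$ have type~$1$, that $J_k$ have type~$2$, and that each of the following four paths satisfy $R$ with $a=\sqrt w$ for its whole duration:
\begin{itemize}
\item the backward outer path of $J_j$, down to time $0$;
\item the forward outer path of $J_j$, over the first half of the gap;
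\item the backward outer path of $J_k$, over the second half of the gap;
\item the forward outer path of $J_k$, up to time $3T$.
\end{itemize}
These six requirements are independent. By Lemma~\ref{lem:R}, they hold with probability at least $ca_1a_2/(N(k-j))$.

They make both windows active. To see this, fix $u\in\Gamma(e,\delta)$ and measure $\ip uW$ from its value at the right endpoint of $J_j$. In the first half of the gap it is at least $-\sqrt w$. Each half of the gap raises it by at least $(2-3\delta)\sqrt t\ge1.7\sqrt t$. So in the second half it is at least $3.4\sqrt t-3\sqrt t>0$. In $J_k$ it is at least $3.4\sqrt t-M\sqrt w>0$, and after $J_k$ it is at least $-\sqrt w$. Thus $J_j$ is active, and so is $J_k$ by the symmetric argument. Summing over $j$ and $k$, we get for large $m$
\[
\E Z\ge c\,a_1a_2\,m.
\]

\emph{Triples.} Let $Z'$ count the pairs contributing to $Z$ together with a choice of a third active window. Suppose that $J_j,J_k,J_l$ are active, with $j<k<l$. Then $H_e$ with $a=\sqrt w$ holds for the path before $J_j$, for the path after $J_l$, and for both halves of each of the two gaps,. Here each piece is read outwards from the adjacent window. These events are independent of each other and of the three types. Their joint probability is at most $C/(N(k-j)(l-k))$. Therefore
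\[
\E Z'\le C\,a_1a_2(a_1+a_2)\,m^2.
\]

If at most two windows are active, then $Z\le1$. Otherwise $Z'\ge Z$. Hence $\P[Z\ge1]\ge\E Z-\E Z'$. By \eqref{eq:thin}, a small enough $\rho=\rho(d)$ gives $\E Z'\le\E Z/2$. We conclude that $\P[Z\ge1]\ge c\,p_1p_2\,m\ge c\,p_1p_2/\delta$.
\end{proof}

\section{Proofs: cut hyperplanes and capacity}\label{sec:proofs}

In the statements about random walks, constants may also depend on the law of $\xi_1$. We assume that $\eta\le1$ and that the covariance matrix is the identity. This loses no generality, since a linear change of coordinates acts on directions by a bi-Lipschitz map and changes $\Cp_L$ by a bounded factor.

We use one strong approximation result \cite{GZ}: for each $n$, the walk can be coupled with $W$ so that $\E\max_{k\le n}|S_k-W_k|^{2+\eta}\le Cn$. Together with Markov's inequality and Gaussian tail bounds, it provides $\beta\in(0,1/4)$ such that
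\begin{equation}\label{eq:coupling}
\P\Bigl[\sup_{r\le n}|S_{\lfloor r\rfloor}-W_r|>n^{1/2-\beta}\Bigr]\le Cn^{-\beta}.
\end{equation}

\subsection{From correlations to capacity}

\begin{proposition}\label{prop:core}
For every non-empty compact $\Theta$ and every integer $L\ge1$, we have $F_\Theta(2^L)\le C\Cp_L(\Theta)$.
\end{proposition}

\begin{proof}
A closed dyadic cube of level $l$ in $\R^d$ has diameter $\delta_l=\sqrt d\,2^{-l}$. Let $l_0$ be the first level with $\delta_l\le\delta_0$, where $\delta_0$ is the constant of Proposition~\ref{prop:key}. Let $l_1$ be the last level with $\delta_l\ge1/L$. If $l_1<l_0$, then $L$ is bounded and \eqref{eq:capfacts} suffices. Since boundedly many cubes of level $l_0$ meet the sphere, we may assume that $\Theta$ lies in one such cube $Q_0$.

Consider the tree of dyadic subcubes of $Q_0$ that meet $\Theta$ and have level $l(Q)\le l_1$. Put $p(Q)=F_{\Theta\cap Q}(2^L)$. Give $Q_0$ the mass $\nu(Q_0)=1$, and split the mass of each cube among its children in proportion to their values of $p$. Define
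\[
\mathcal E(Q)=\sum_{Q'}2^{l(Q')}\Bigl(\frac{\nu(Q')}{\nu(Q)}\Bigr)^2,
\]
where $Q'$ runs over $Q$ and its descendants. We claim that, for a large constant $K$,
\begin{equation}\label{eq:energy}
\mathcal E(Q)+2^{l(Q)}\le K/p(Q).
\end{equation}

At level $l_1$ this is Lemma~\ref{lem:apriori}. Let $Q$ have level $l<l_1$, and suppose that \eqref{eq:energy} holds for its children $Q_i$. Write $p_i=p(Q_i)$ and $\Sigma=\sum_ip_i$. The event for $Q$ is the union of the events for its children. Hence $\Sigma\ge p(Q)$, and $\Sigma-p(Q)$ is at least the probability of the intersection of any two of them. There are at most $2^d$ children, so Proposition~\ref{prop:key} gives
\[
2^{l+1}\sum_{i\ne j}p_ip_j\le C(\Sigma-p(Q)).
\]
Since $\mathcal E(Q)=2^l+\sum_i(p_i/\Sigma)^2\mathcal E(Q_i)$, we obtain
\begin{align*}
\mathcal E(Q)+2^l&\le\frac K\Sigma+2^{l+1}\Bigl(1-\sum_i\frac{p_i^2}{\Sigma^2}\Bigr)\le\frac K\Sigma+C\,\frac{\Sigma-p(Q)}{\Sigma^2}\\
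&\le\frac K\Sigma+C\Bigl(\frac1{p(Q)}-\frac1\Sigma\Bigr)\le\frac K{p(Q)},
\end{align*}
provided that $K\ge C$. This proves \eqref{eq:energy}.

Place the mass of each cube $Q$ of level $l_1$ at a point of $\Theta\cap Q$. This defines a probability measure $\mu$ on $\Theta$. For $u,v\in Q_0$,
\[
\min\{|u-v|^{-1},L\}\le C\sum_{l=l_0}^{l_1}2^l\,\mathbf 1_{\{|u-v|\le\delta_l\}}.
\]
Each cube of level $l$ is within distance $\delta_l$ of boundedly many cubes of that level, and $2\nu(Q)\nu(Q')\le\nu(Q)^2+\nu(Q')^2$. Thus $I_L(\mu)\le C\mathcal E(Q_0)\le C/F_\Theta(2^L)$.
\end{proof}

\subsection{Upper bounds in Theorems~\ref{th:walk} and~\ref{th:BM}}
We first remove the restriction to the core. We claim that for $T=2^L$ with an integer $L\ge3$,
\begin{equation}\label{eq:all}
\P[W\text{ has an approximate cut on }[0,T]\text{ with }u\in\Theta]\le C\Cp_L(\Theta).
\end{equation}
By a finite covering, we may assume that $\Theta$ lies in a cap of radius $1/(2C_0)$. Replacing $W_r$ by $W_T-W_{T-r}$ preserves the directions of approximate cuts, so it suffices to treat cut times $t\le T/2$.

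Let $t\in[v,2v]$, where $v=2^i$ and $1\le i\le L-2$. Apply \eqref{eq:outer} to $J=[0,3v]$, whose forward outer path has duration at least $T/4$. By \eqref{eq:cap1} with $\gamma=1/2$, Lemma~\ref{lem:good}, Proposition~\ref{prop:core} and \eqref{eq:capfacts}, such a cut has probability at most
\[
C(v/T)^{1/4}F_\Theta(v)\le C\,2^{-(L-i)/4}\,\frac Li\,\Cp_L(\Theta).
\]
Since $L/i\le1+L-i$, the sum over $i$ is at most $C\Cp_L(\Theta)$. In the same way, with $J=[0,2]$, cut times $t\le2$ contribute at most $CT^{-1/4}\le C\Cp_L(\Theta)$. This proves \eqref{eq:all}.

By scaling, \eqref{eq:all} gives $\pi(\Theta)\le C\Cp_L(\Theta)$ for all large $L$. Letting $L\to\infty$ proves the upper bound in Theorem~\ref{th:BM}.

For the walk, we may assume that $n$ is large. Let $T=2^L$ be the largest scale not exceeding $n^{2\beta}/4$. Suppose that the walk has a cut time in direction $u$ and that the event in \eqref{eq:coupling} does not occur. Then the Brownian motion $\sqrt{T/n}\,W_{nr/T}$, $0\le r\le T$, has an approximate cut in direction $u$. Hence $\pi_n(\Theta)\le C\Cp_L(\Theta)+Cn^{-\beta}$. As $L\asymp\log n$, the upper bound in Theorem~\ref{th:walk} follows from \eqref{eq:capfacts}.\qed

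\subsection{Lower bounds in Theorems~\ref{th:walk} and~\ref{th:BM}}
Let $\tau_u=\min\{k\ge1:\ip u{S_k}\le0\}$. The Sparre Andersen identity \cite[Section~XII.7]{Feller} states that
\[
\sum_{k\ge0}\P[\tau_u>k]z^k=\exp\sum_{k\ge1}\frac{z^k}k\P[\ip u{S_k}>0],\qquad0\le z<1.
\]
The Berry--Esseen bound gives $|\P[\ip u{S_k}>0]-\frac12|\le Ck^{-\eta/2}$ uniformly in $u$. So the series is comparable to $(1-z)^{-1/2}$. Its coefficients are monotone, and therefore, uniformly in $u$ and $k\ge0$,
\begin{equation}\label{eq:persist}
\P[\tau_u>k]\asymp(k+1)^{-1/2},\qquad\E\bigl[|S_k|^2\bigm|\tau_u>k\bigr]\le Ck.
\end{equation}
The second estimate follows from the first and $\E|S_{k\wedge\tau_u}|^2=d\,\E[k\wedge\tau_u]\le C\sqrt k$.

For $k\in[n/3,2n/3]$, let $A(k,u)$ be the event that $k$ is a strict cut time in direction $u$. By \eqref{eq:persist}, $\P[A(k,u)]\asymp1/n$.

\begin{lemma}\label{lem:two}
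Let $u,v$ make an angle at most $\pi/2$, and let $k$ and $k'=k+j\ge k$ lie in $[n/3,2n/3]$. With $t=\max\{j,\lceil n^{1-\beta}\rceil\}$,
\[
\P[A(k,u)\cap A(k',v)]\le\frac C{n(j+1)}\Bigl(\frac tn\Bigr)^{|u-v|/(2\pi)}.
\]
\end{lemma}

\begin{proof}
On the event in question, the following walks have positive projections:
\begin{itemize}
\item $S_k-S_{k-\cdot}$ on $u$, for $k$ steps;
\item $S_{k+\cdot}-S_k$ on $u$, for $\lfloor j/2\rfloor$ steps;
\item $S_{k'}-S_{k'-\cdot}$ on $v$, for $\lceil j/2\rceil$ steps;
\item $S_{k'+\cdot}-S_{k'}$ on $v$, for $n-k'$ steps.
\end{itemize}
These walks are independent, so \eqref{eq:persist} gives the bound $C/(n(j+1))$. This suffices if $t>n/6$.

Let $t\le n/6$, and keep only the first $t$ steps of the last walk. The four conditions then have probability at most $Cn^{-1/2}(j+1)^{-1}t^{-1/2}$. Given them, $X=|S_{k'}-S_k|+|S_{k'+t}-S_{k'}|$ has second moment at most $Ct$, by \eqref{eq:persist}. The independent walk $S_{k'+t+\cdot}-S_{k'+t}$ makes at least $n/6$ steps, and its projections on both $u$ and $v$ must stay above $-X$. By \eqref{eq:coupling} and Lemma~\ref{lem:wedge}, given $X$ this has probability at most
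\[
C\Bigl(\frac{X+n^{1/2-\beta}}{\sqrt n}\Bigr)^\alpha+Cn^{-\beta}.
\]
Since $\alpha\le2$ and $t\ge n^{1-\beta}$, the conditional mean of this expression is at most $C(t/n)^{\alpha/2}$. Finally, $\alpha-1\ge|u-v|/\pi$.
\end{proof}

Write $\theta=|u-v|/(2\pi)$ and sum the bound of Lemma~\ref{lem:two} over $k$ and $j$. The sum is at most $C\log n$. For $\theta>0$ it is also at most $Cn^{-\beta\theta}\log n+C/\theta\le C/\theta$. Thus
\begin{equation}\label{eq:second}
\sum_{k,k'}\P[A(k,u)\cap A(k',v)]\le C\min\{|u-v|^{-1},\log n\}.
\end{equation}

Take a probability measure $\mu$ on $\Theta$ that minimizes $I_{\log n}$. Some cap of angular radius $\pi/4$ has $\mu$-measure at least $c$. Restrict $\mu$ to this cap and normalize it, which multiplies the energy by at most a constant. The variable $Z=\int\sum_k\mathbf 1_{A(k,u)}\,\mu(du)$ has $\E Z\ge c$, and $\E Z^2\le CI_{\log n}(\mu)$ by \eqref{eq:second}. Therefore
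\[
\P[Z>0]\ge\frac{(\E Z)^2}{\E Z^2}\ge c\Cp_{\log n}(\Theta).
\]
This completes the proof of Theorem~\ref{th:walk}.

Apply this bound to the Gaussian walks $(W_{k/n})_{0\le k\le n}$. By Fatou's lemma, with probability at least $c\Cp_\infty(\Theta)$ infinitely many of them have a cut time $k$ with $k/n\in[1/3,2/3]$ and direction in $\Theta$. By compactness and continuity, $W$ then has a cut time in $[1/3,2/3]$ with direction in $\Theta$. This completes the proof of Theorem~\ref{th:BM}.\qed

\subsection{Proofs of Theorem~\ref{th:intro} and Corollary~\ref{cor:dim}}

\begin{proof}[Proof of Theorem~\ref{th:intro}]
We estimate $\Cp_L(\Sp)$ and put $L=\log n$. For $d=1$ the sphere has two points, and its capacity is of order $1/L$. For $d\ge3$ the uniform measure has finite energy $I_\infty$. For $d=2$ the uniform measure has $I_L\le C(1+\log L)$. Conversely, divide the circle into arcs of length at most $r\le1$ and apply the Cauchy--Schwarz inequality. This shows that every probability measure $\mu$ satisfies $(\mu\otimes\mu)\{|u-v|\le r\}\ge cr$. Hence $I_L(\mu)\ge c\int_1^Lx^{-1}\,dx=c\log L$.
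\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
For a compact interval $J$, let $U_J$ be the compact set of directions that have a cut time on $J$ in its middle third. Then $U$ is the union of the $U_J$ over the intervals with rational endpoints. All the $U_J$ have the same law, and they are independent for disjoint intervals. So Theorem~\ref{th:BM} gives the dichotomy for $U\cap\Theta$.

For the dimension we use the standard codimension argument. Let $\Lambda$ be an independent fractal percolation in $[-1,1]^d$ that retains dyadic subcubes with probability $2^{-b}$. Hawkes' theorem \cite[Theorem~9.5]{MP} says the following about a compact set $A$. If $\dim A<b$, then $A\cap\Lambda$ is a.s.\ empty. If $\dim A>b$, then $A\cap\Lambda$ is non-empty with positive probability, and the essential supremum of $\dim(A\cap\Lambda)$ equals $\dim A-b$. Recall also that $\Cp_\infty(A)$ vanishes if $\dim A<1$ and is positive if $\dim A>1$.

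Suppose that $\Cp_\infty(\Theta)>0$, so that $\dim\Theta\ge1$. If $\dim\Theta-1<b<\dim\Theta$, then $\Theta\cap\Lambda$ a.s.\ has zero capacity and misses $U_J$. By Fubini's theorem, $\dim(U_J\cap\Theta)\le b$ a.s. If $0<b<\dim\Theta-1$, then with positive probability $\Theta\cap\Lambda$ has positive capacity and meets $U_J$. Hence $\dim(U_J\cap\Theta)\ge b$ with positive probability. Taking infinitely many disjoint intervals, we get $\dim(U\cap\Theta)\ge b$ a.s.
\end{proof}

\section{Open questions}

Our estimates do not identify the constants. A formal second moment calculation, together with an exponential conditional limit law as for critical branching processes, suggests the following. We have not proved it.

\begin{conjecture}
For every admissible planar walk, $\pi_n(\mathbb S^1)\sim2/\log\log n$.
\end{conjecture}

The mean \eqref{eq:mean} and the upper bound of \cite{Peres} need no moment assumptions, whereas our proof passes through Brownian motion.

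\begin{problem}
Is there an absolute constant $C$ such that $\pi_n(\mathbb S^1)\le C/\log\log n$ for all planar walks whose increments are symmetric and charge no line?
\end{problem}

\begin{problem}
For $d\ge3$, compute the probability $\pi(\Sp)$ that a Brownian path is cut by some hyperplane.
\end{problem}

\begin{thebibliography}{99}

\bibitem{BB} R.~F. Bass and K.~Burdzy. Cutting Brownian paths. \emph{Mem. Amer. Math. Soc.}, 137(657), 1999.

\bibitem{BZ} A.~Bolotin and D.~Zaporozhets. Absorption probabilities of random walks without symmetry or general position. Preprint, arXiv:2610.33216, 2026.

\bibitem{DEK} A.~Dvoretzky, P.~Erd\H os, and S.~Kakutani. Nonincrease everywhere of the Brownian motion process. In \emph{Proc. 4th Berkeley Sympos. Math. Statist. and Prob.}, Vol.~II, pages 103--116, 1961.

\bibitem{Feller} W.~Feller. \emph{An introduction to probability theory and its applications}, Vol.~II. Second edition, Wiley, 1971.

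\bibitem{GZ} F.~G\"otze and A.~Yu. Zaitsev. Bounds for the rate of strong approximation in the multidimensional invariance principle. \emph{Theory Probab. Appl.}, 53:59--80, 2009.

\bibitem{Kab} Z.~Kabluchko. Brownian convex hulls in arbitrary dimension: absorption and intersection probabilities. Preprint, arXiv:2611.00381, 2026.

\bibitem{KVZ} Z.~Kabluchko, V.~Vysotsky, and D.~Zaporozhets. Convex hulls of random walks, hyperplane arrangements, and Weyl chambers. \emph{Geom. Funct. Anal.}, 27:880--918, 2017.

\bibitem{KVZ2} Z.~Kabluchko, V.~Vysotsky, and D.~Zaporozhets. Convex hulls of random walks: expected number of faces and face probabilities. \emph{Adv. Math.}, 320:595--629, 2017.

\bibitem{Lawler} G.~F. Lawler. Hausdorff dimension of cut points for Brownian motion. \emph{Electron. J. Probab.}, 1, paper~2, 1996.

\bibitem{Lyons} R.~Lyons. Random walks, capacity and percolation on trees. \emph{Ann. Probab.}, 20:2043--2088, 1992.

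\bibitem{MP} P.~M\"orters and Y.~Peres. \emph{Brownian motion}. Cambridge University Press, 2010.

\bibitem{PP} R.~Pemantle and Y.~Peres. Galton--Watson trees with the same mean have the same polar sets. \emph{Ann. Probab.}, 23:1102--1124, 1995.

\bibitem{Peres} Y.~Peres. Points of increase for random walks. \emph{Israel J. Math.}, 95:341--347, 1996.

\bibitem{Spitzer} F.~Spitzer. Some theorems concerning 2-dimensional Brownian motion. \emph{Trans. Amer. Math. Soc.}, 87:187--197, 1958.

\end{thebibliography}

\end{document}
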